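\documentclass[10pt]{llncs}
\usepackage{amsmath,amssymb}
\usepackage{algorithm,algorithmic}
\usepackage[a4paper,margin=2.5cm]{geometry}
\spnewtheorem{fact}{Fact}{\bfseries}{\itshape}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tr}{\mathrm{tr}}
\renewcommand{\algorithmicrequire}{\textbf{Input:}}
\begin{document}

\title{The Approximation Threshold for Flat Fitting in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Given $n$ points in $\R^d$, the flat fitting problem asks for a $j$-dimensional flat that minimizes the largest distance to the points. The known approximation schemes, including the sub-linear time scheme that handles outliers, are efficient only for very small $j$. For general $j$, there has been a gap since 2002 between an $O(\sqrt{\log n})$-approximation and a lower bound of $(\log n)^c$ for a small constant $c$. We close this gap, including the leading constant. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no polynomial time algorithm has ratio $(1-\epsilon)\sqrt{2\ln n}$, even for computing the width of a point set, whereas the ratio $\sqrt{2\ln n}+O(1)$ is achievable for every $j$. If an $\eta$ fraction of the points may be discarded, we obtain the ratio $\sqrt{2\ln(1/\eta)}+O(1)$ in time $\mathrm{poly}(j/\eta)\cdot d$, and the leading constant is again optimal. The same reduction shows that maximizing a quadratic form over $\{-1,1\}^n$ is hard to approximate within $(1-\epsilon)\ln n$, which matches the known $O(\log n)$ upper bound up to a constant factor.
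\end{abstract}

\section{Introduction}

Covering a point set with a simple shape is a basic task in computational geometry and data analysis. In the \emph{flat fitting} problem, the shape is the set of points within a given distance of a $j$-dimensional affine subspace, and this distance is to be minimized. The case $j=0$ is the minimum enclosing ball, the case $j=1$ is the thinnest cylinder, and the case $j=d-1$ is the \emph{width} of the point set. In general, the problem is the worst-case counterpart of principal component analysis.

Large data sets call for algorithms that tolerate outliers and read only a few points. Ding~\cite{Ding} developed a sampling framework that meets both requirements for several shapes. For flat fitting with a $\gamma$ fraction of outliers, it gives a $(1+\epsilon)$-approximation that discards a $(1+\delta)\gamma$ fraction of the points, in time independent of $n$ and linear in $d$. However, the running time is doubly exponential in $j$, as is that of the underlying algorithm of Har-Peled and Varadarajan~\cite{HV}. Since useful subspaces often have many dimensions, it is important to understand what remains possible when $j$ is part of the input.

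\subsection{Our Contributions}

We study the following question: \textbf{how well can flat fitting be approximated in time polynomial in $j$?} Even without outliers, and even if the algorithm reads the whole input, the answer has been unknown. Varadarajan, Venkatesh, Ye and Zhang~\cite{VVYZ} gave an $O(\sqrt{\log n})$-approximation. They also proved a lower bound of $(\log n)^c$ for some small $c>0$, assuming that NP has no quasi-polynomial time algorithms. To the best of our knowledge, neither exponent has been improved since.

We show that \textbf{the threshold is $\sqrt{2\ln n}$}. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, the width cannot be approximated within $(1-\epsilon)\sqrt{2\ln n}$ in polynomial time, for any constant $\epsilon>0$ (Theorem~\ref{thm-hard}). Conversely, the ratio $\sqrt{2\ln n}+O(1)$ can be achieved for every $j$ (Theorem~\ref{thm-poly}).

The same constant governs the \textbf{sub-linear time} setting. We give an algorithm that samples $\mathrm{poly}(j/\eta)$ points and returns a flat covering all but an $\eta$ fraction of the input, with ratio $\sqrt{2\ln(1/\eta)}+O(1)$ (Theorem~\ref{thm-sub}). When $\eta$ is part of the input, the leading constant cannot be improved, even in polynomial time (Corollary~\ref{cor-out}). The algorithm tolerates a $\mathrm{poly}(\eta/j)$ fraction of true outliers. It therefore discards many more points than there are outliers, unlike the algorithm of~\cite{Ding}.

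The lower bound rests on two tools. \textbf{Star Sampling} turns a label cover instance into a distribution of points. If the instance is satisfiable, then in some direction every point has projection exactly $\pm1$. If it is far from satisfiable, then in every direction the projection has the tail of a standard Gaussian or a heavier one. The \textbf{Tail Lemma} proves the latter statement for sums of independent variables that need not be small, but only have small variances. The gap is then the ratio between the maximum of $n$ Gaussians and the maximum of $n$ signs. The number of points is polynomial in the alphabet size, so no long code is needed.

Finally, the reduction determines the order of the approximation threshold for \textbf{quadratic programming}. Maximizing a quadratic form with zero diagonal over $\{-1,1\}^n$ is hard within $(1-\epsilon)\ln n$. For arbitrary quadratic forms over $[-1,1]^n$ we obtain the sharp bound $(2-\epsilon)\ln n$ (Theorem~\ref{thm-qp}).

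\subsection{Related Work}

\textbf{Flat fitting for small $j$.} Core-sets yield linear time approximation schemes for the minimum enclosing ball~\cite{BC} and for every fixed $j$~\cite{HV,Pan}. Shyamalkumar and Varadarajan~\cite{SV} treated sums of powers of distances. Ding~\cite{Ding} made the scheme of~\cite{HV} sub-linear in the presence of outliers. For recent hardness results on fitting several flats, see~\cite{BFG}.

\textbf{Flat fitting for large $j$.} Computing the width is NP-hard~\cite{GK}, and so is approximating it within any constant~\cite{Bri}. The semidefinite rounding of Nemirovski, Roos and Terlaky~\cite{NRT} gives the ratio $O(\sqrt{\log n})$ for the width, and~\cite{VVYZ} extends this bound to all $j$. For the $\ell_p$ norm of the distances, with $p$ a constant, the threshold for hyperplanes is the $p$-th norm of a Gaussian~\cite{DTV,GRSW}. These hardness results use random signs, as we do, but they require a constant $p$. Our rounding refines the eigenvalue grouping of~\cite{VVYZ,DTV}. Hardt and Moitra~\cite{HM} gave evidence that with many outliers, even exact subspace recovery is intractable.

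\textbf{Quadratic programming.} An $O(\log n)$-approximation is known~\cite{NRT,CW}, and the semidefinite relaxation has a matching integrality gap~\cite{AMMN}. Under quasi-polynomial reductions, Arora \emph{et al.}~\cite{ABHKS} proved hardness $(\log n)^c$ for some $c>0$. Khot and Safra~\cite{KS} raised the exponent to $1/6-o(1)$, and Minzer and Zheng~\cite{MZ} raised it to $1-o(1)$. These reductions use the long code, so the ratio depends on the trade-off between soundness and alphabet size. Our reduction does not depend on this trade-off, and it runs in randomized polynomial time.

\textbf{Set cover.} In Star Sampling, each label of a vertex is assigned to a random neighbor. This idea comes from the partition systems of Lund and Yannakakis~\cite{LY} and Feige~\cite{Fei}, which give the threshold $\ln n$ for set cover.

\section{Definitions and Preliminaries}

Point sets may contain repeated points, and $\|\cdot\|$ is the Euclidean norm. A \emph{$j$-flat} is an affine subspace of dimension $j$, where $0\le j<d$. \emph{Random signs} are independent and uniform in $\{-1,1\}$.

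\begin{definition}[Flat Fitting]
For a set $P$ of $n$ points in $\R^d$, let $Rad_j(P)$ be the minimum of $\max_{p\in P}\dist(p,F)$ over all $j$-flats $F$. For $\gamma\in[0,1)$, let $Rad_j(P,\gamma)$ be the minimum of $Rad_j(P')$ over all $P'\subseteq P$ with $|P'|\ge(1-\gamma)n$.
\end{definition}

The width of $P$ is $2Rad_{d-1}(P)$. If $P=-P$, moving a hyperplane to the origin cannot increase its largest distance to $P$. Hence
\begin{equation}\label{eq-width}
Rad_{d-1}(P)=\min_{\|x\|=1}\max_{p\in P}|\langle p,x\rangle|\qquad\text{if }P=-P.
\end{equation}

\begin{definition}[Label Cover]
An instance consists of a bipartite multigraph $(U,V,E)$ without isolated vertices, a probability distribution $\mu$ on $E$, alphabets $\Sigma$ and $\Gamma$, and a map $\pi_e:\Sigma\to\Gamma$ for each edge $e$. We write $u(e)\in U$ and $v(e)\in V$ for the endpoints of $e$. A labeling $\ell$ assigns labels from $\Sigma$ to $U$ and from $\Gamma$ to $V$. It satisfies $e$ if $\pi_e(\ell(u(e)))=\ell(v(e))$. The \emph{value} of the instance is the largest $\mu$-measure of the edges satisfied by one labeling.

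The instance is \emph{$N$-normal} if the sets $U,V,E,\Sigma,\Gamma$ have size at most $N$, every edge has $\mu(e)\ge1/N$, and $u(e)$ is uniform on $U$ when $e\sim\mu$.
\end{definition}

\begin{fact}[Dinur and Steurer~\cite{DS}, building on~\cite{MR}]\label{fact-lc}
For every constant $c>0$, given a label cover instance with uniform $\mu$ whose graph and alphabets have size at most $N_0$, it is NP-hard to decide whether its value is $1$ or at most $(\ln N_0)^{-c}$.
\end{fact}

To make such an instance normal, replace each $u\in U$ by $\deg(u)$ copies. Each copy receives all the edges of $u$, each with probability $1/(|E|\deg(u))$. The value does not change, because for a fixed labeling of $V$ all the copies have the same best label. The new instance is $N$-normal for $N=N_0^2$. Taking $c=4$, we conclude that \textbf{it is NP-hard to decide whether an $N$-normal instance has value $1$ or at most $(\ln N)^{-3}$}.

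\begin{fact}[Net theorem~\cite{HW,BEHW}]\label{fact-net}
Fix a probability distribution, a family of sets with VC dimension $D\ge1$, and $p\in(0,1/2]$. With probability at least $0.99$, an independent sample of size $O(\frac Dp\log\frac1p)$ meets every set in the family that has probability at least $p$.
\end{fact}

In $\R^d$, half-spaces have VC dimension $d+1$, and the sets defined by one quadratic inequality have VC dimension at most $(d+2)^2$. We also use two standard estimates. If $Z=\sum_i\sigma_ic_i$ for random signs $\sigma_i$, and $w=\sum_ic_i^2$, then
\begin{equation}\label{eq-rad}
\E Z^4\le3w^2,\qquad \E e^{\theta Z^2}\le(1-2\theta w)^{-1/2}\quad\text{for }0\le2\theta w<1.
\end{equation}

\section{Two Key Lemmas for the Lower Bound}\label{sec-key}

Throughout this section and Sections~\ref{sec-hard} and~\ref{sec-qp}, we fix a constant $\alpha\in(0,1/20]$ and let $k=\lceil8/\alpha^2\rceil$. We state both lemmas first, and prove them in Sections~\ref{sec-p1} and~\ref{sec-p2}.

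A single random sign never exceeds its standard deviation, whereas a sum of many tiny signs has a Gaussian tail. Our reduction also produces a third kind of sum, whose terms are usually small but occasionally large. The first lemma says that such terms cannot make the tail lighter. It is enough that each term has a small share of the variance.

\begin{lemma}[Tail Lemma]\label{lem-tail}
Let $t\ge2/\alpha$ and $H\ge1$. Let $X_1,\dots,X_R$ be independent symmetric random variables, each taking finitely many values. Suppose that
\[
\sum_b\E X_b^2=1,\qquad \E X_b^2\le\frac{\alpha}{8t^2},\qquad \E X_b^4\le H(\E X_b^2)^2
\]
for every $b$. Then
\[
\Pr\Big[\sum_bX_b\ge t\Big]\ge\min\Big\{e^{-(1+10\alpha)t^2/2},\ \frac12\Big(\frac{\alpha^2}{2H}\Big)^k\Big\}.
\]
\end{lemma}

Now consider an $N$-normal instance. We work in the space $\R^{U\times\Sigma}$, with standard basis vectors $\mathbf e_{u,a}$. For a vector $x$ in this space, $x_u\in\R^\Sigma$ denotes its block at $u$. Algorithm~\ref{alg-star} draws one point $s$.

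\begin{algorithm}
\caption{Star Sampling}\label{alg-star}
\begin{algorithmic}[1]
\REQUIRE An $N$-normal label cover instance.
\STATE Toss a fair coin to choose between Step 2 and Step 3. All the $\sigma$'s below are random signs.
\STATE \emph{(Vertex point.)} Pick $u\in U$ uniformly, and output $s=\sum_{a\in\Sigma}\sigma_a\mathbf e_{u,a}$.
\STATE \emph{(Star point.)} Pick $v\in V$ uniformly. Independently for each $b\in\Gamma$, draw an edge $e_b$ from $\mu$ conditioned on $v(e_b)=v$. Output
\[
s=\sum_{b\in\Gamma}\ \sum_{a\in\pi_{e_b}^{-1}(b)}\sigma_{b,a}\,\mathbf e_{u(e_b),a}.
\]
\end{algorithmic}
\end{algorithm}

For a fixed direction $x$, the projection of a star point is a sum of independent terms, one for each label $b$. If $x$ encodes a satisfying labeling, only the term of the true label of $v$ is nonzero. Conversely, if at many vertices one term has a noticeable share of the variance, we can decode a good labeling. So for an instance of small value, Lemma~\ref{lem-tail} applies at some vertex. The vertex points serve only to exclude directions with a very large block.

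\begin{lemma}[Star Sampling]\label{lem-star}
Let $N$ be sufficiently large in terms of $\alpha$, and let $t=\sqrt{4k\ln N}$.
\begin{enumerate}
\item[(i)] If the value is $1$, there is $x^*\in\{0,1\}^{U\times\Sigma}$ with $\|x^*\|^2=|U|$ such that $|\langle s,x^*\rangle|=1$ for every possible output $s$.
\item[(ii)] If the value is at most $(\ln N)^{-3}$, then every $x$ with $\|x\|^2=|U|$ satisfies
\[
\Pr\big[\langle s,x\rangle\ge(1-\alpha)t\big]\ge\frac1{2N}\,e^{-(1+10\alpha)t^2/2}.
\]
\end{enumerate}
\end{lemma}

\subsection{Proof of Lemma~\ref{lem-tail}}\label{sec-p1}

Let $B=\alpha^2t/8$, so that $kB\ge t$. Call an index $b$ \emph{spiky} if
\[
\E\big[X_b^2\mathbf 1_{|X_b|>B}\big]>\alpha\,\E X_b^2 .
\]

\textbf{Case 1: at least $k$ indices are spiky.} For a spiky $b$, the Cauchy--Schwarz inequality gives
\[
\alpha\,\E X_b^2<\big(\E X_b^4\cdot\Pr[|X_b|>B]\big)^{1/2}.
\]
By the bound on the fourth moment and by symmetry, $\Pr[X_b>B]\ge\alpha^2/(2H)$. Fix $k$ spiky indices. Their variables all exceed $B$ with probability at least $(\alpha^2/2H)^k$. Independently, the sum of the other variables is nonnegative with probability at least $1/2$. This gives the second bound in the lemma.

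\textbf{Case 2: fewer than $k$ indices are spiky.} The spiky indices have total variance at most $\frac8{\alpha^2}\cdot\frac{\alpha}{8t^2}\le\alpha$. Let $Y_b=X_b\mathbf 1_{|X_b|\le B}$ and $Y=\sum_bY_b$. Then
\begin{equation}\label{eq-var}
(1-\alpha)^2\le\sum_b\E Y_b^2\le1 .
\end{equation}
Conditioned on all the $Y_b$, the remainder $\sum_b(X_b-Y_b)$ is symmetric. Therefore
\begin{equation}\label{eq-half}
\Pr\Big[\sum_bX_b\ge t\Big]\ge\frac12\Pr[Y\ge t].
\end{equation}

We bound the right-hand side by Cram\'er's change of measure. Define
\[
\Lambda(\lambda)=\ln\E e^{\lambda Y}=\sum_b\ln\E\cosh(\lambda Y_b).
\]
For $0\le\lambda\le4t$ we have $\lambda^2\E Y_b^2/2\le\alpha$. Also, $\cosh y\ge1+y^2/2$ for all $y$, and $\ln(1+y)\ge(1-\alpha)y$ for $0\le y\le\alpha$. Together with (\ref{eq-var}), these inequalities give
\begin{equation}\label{eq-mgf}
\Lambda(\lambda)\ge(1-3\alpha)\lambda^2/2\qquad\text{for }0\le\lambda\le4t .
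\end{equation}
The function $\Lambda$ is convex and $\Lambda(0)=\Lambda'(0)=0$. Moreover,
\[
\Lambda'(4t)\ge\Lambda(4t)/(4t)\ge2(1-3\alpha)t>(1+\alpha)t.
\]
So we can fix $\lambda\in(0,4t)$ with $\Lambda'(\lambda)=(1+\alpha)t$.

Let $Q$ be the probability measure with density $e^{\lambda Y-\Lambda(\lambda)}$. Under $Q$ the variables $Y_b$ remain independent, and $\E_QY=(1+\alpha)t$. For $|y|\le B$, the inequality $\cosh(\lambda y)\le1+|\sinh(\lambda y)|$ implies
\[
y^2\cosh(\lambda y)\le y^2+By\sinh(\lambda y).
\]
Using the symmetry of $Y_b$ and $\E\cosh(\lambda Y_b)\ge1$, we obtain
\[
\E_QY_b^2=\frac{\E[Y_b^2\cosh(\lambda Y_b)]}{\E\cosh(\lambda Y_b)}\le\E Y_b^2+B\,\E_QY_b .
\]
Summing over $b$ gives $\mathrm{Var}_Q(Y)\le1+2Bt\le\alpha^2t^2/2$. By Chebyshev's inequality, the event $t\le Y\le(1+2\alpha)t$ has $Q$-probability at least $1/2$. Consequently,
\[
\Pr[Y\ge t]\ge\frac12e^{\Lambda(\lambda)-(1+2\alpha)t\lambda}
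\ge\frac12\exp\Big(-\frac{(1+2\alpha)^2}{1-3\alpha}\cdot\frac{t^2}2\Big)
\ge\frac12e^{-(1+9\alpha)t^2/2}.
\]
The second step uses (\ref{eq-mgf}) and minimizes a quadratic in $\lambda$, and the third uses $\alpha\le1/20$. Since $e^{-\alpha t^2/2}\le1/4$, inequality (\ref{eq-half}) yields the first bound in the lemma.\qed

\subsection{Proof of Lemma~\ref{lem-star}}\label{sec-p2}

\textbf{Part (i).} Let $\ell$ satisfy all the edges, and put $x^*=\sum_u\mathbf e_{u,\ell(u)}$. A vertex point has inner product $\sigma_{\ell(u)}$ with $x^*$. Consider a star point at $v$. The term of $b$ contributes a sign if $\pi_{e_b}(\ell(u(e_b)))=b$, and contributes $0$ otherwise. Since $e_b$ is satisfied, this condition is equivalent to $b=\ell(v)$. Thus exactly one term contributes.

\textbf{Part (ii).} Suppose first that $\|x_u\|>2t$ for some $u$, and let $Z=\sum_a\sigma_ax_u(a)$. By (\ref{eq-rad}) and the Paley--Zygmund inequality, $\Pr[Z^2\ge\|x_u\|^2/4]\ge3/16$. Hence $\Pr[Z\ge t]\ge3/32$. The algorithm outputs a vertex point at $u$ with probability at least $1/(2N)$, so the claim follows for large $N$.

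From now on, assume $\|x_u\|\le2t$ for all $u$. For an edge $e$, a vertex $v\in V$ and a label $b\in\Gamma$, define
\[
w_{e,b}=\sum_{a\in\pi_e^{-1}(b)}x_{u(e)}(a)^2,\qquad
w_{v,b}=\E_{e\sim\mu}\big[w_{e,b}\mid v(e)=v\big].
\]
Let $W_v=\sum_bw_{v,b}$ and $M_v=\max_bw_{v,b}$. Below, $\E_v$ refers to the distribution of $v(e)$ for $e\sim\mu$. Since $u(e)$ is uniform,
\begin{equation}\label{eq-W}
\E_vW_v=\E_{e\sim\mu}\|x_{u(e)}\|^2=\|x\|^2/|U|=1 .
\end{equation}

We construct a random labeling. Each $v$ receives a label $b$ with $w_{v,b}=M_v$. Each $u$ receives a random label that equals $a$ with probability at least $x_u(a)^2/(4t^2)$; this is possible because these numbers sum to at most $1$. The expected measure of the satisfied edges is at least $\E_vM_v/(4t^2)$. Therefore
\begin{equation}\label{eq-M}
\E_vM_v\le4t^2(\ln N)^{-3}.
\end{equation}
Let $\kappa=\alpha/(8t^2)$. Since $t^4=16k^2\ln^2N$, inequalities (\ref{eq-W}) and (\ref{eq-M}) give, for large $N$,
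\[
\E_v\big[W_v-M_v/\kappa\big]\ge1-\frac{32t^4}{\alpha\ln^3N}\ge1-\alpha .
\]
So there is a vertex $v$ with $W_v\ge1-\alpha$ and $M_v\le\kappa W_v$.

Condition on the event that the algorithm outputs a star point at this vertex. This event has probability at least $1/(2N)$. Then $\langle s,x\rangle=\sqrt{W_v}\sum_bX_b$, where
\[
X_b=W_v^{-1/2}\sum_{a\in\pi_{e_b}^{-1}(b)}\sigma_{b,a}\,x_{u(e_b)}(a).
\]
The $X_b$ are independent and symmetric. Their variances $w_{v,b}/W_v$ sum to $1$ and are at most $\kappa$. Each edge $e$ at $v$ has conditional probability at least $1/N$, so $w_{e,b}\le Nw_{v,b}$. By (\ref{eq-rad}),
\[
\E X_b^4\le3W_v^{-2}\,\E\, w_{e_b,b}^2\le3N(\E X_b^2)^2 .
\]
Thus Lemma~\ref{lem-tail} applies with $H=3N$. For $N\ge12/\alpha^2$, its second bound is at least $N^{-2k}=e^{-t^2/2}$, so the minimum is attained by the first bound. Finally, $\sum_bX_b\ge t$ implies $\langle s,x\rangle\ge\sqrt{1-\alpha}\,t\ge(1-\alpha)t$.\qed

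\section{Hardness of Flat Fitting}\label{sec-hard}

Lemma~\ref{lem-star} concerns a distribution with exponentially large support. We now replace it by a sample of polynomial size. Keep $t=\sqrt{4k\ln N}$, and set
\[
d=|U||\Sigma|\le N^2,\qquad m=\big\lceil e^{(1+11\alpha)t^2/2}\big\rceil,\qquad G=(1-\alpha)t .
\]
Since $e^{t^2/2}=N^{2k}$, the number $m$ is polynomial in $N$. Let $A$ be the $m\times d$ matrix whose rows are independent outputs of Algorithm~\ref{alg-star}. Its entries are integers of absolute value at most $N$.

\begin{lemma}\label{lem-gap}
Let $N$ be sufficiently large. If the value is $1$, then $Ax^*\in\{-1,1\}^m$. If the value is at most $(\ln N)^{-3}$, then with probability at least $0.99$,
\begin{equation}\label{eq-gap}
\|Ax\|_\infty\ge G\,\|x\|/\sqrt{|U|}\qquad\text{for all }x\in\R^d .
\end{equation}
\end{lemma}
\begin{proof}
The first claim is Lemma~\ref{lem-star}(i). For the second, we may scale $x$ so that $\|x\|^2=|U|$. By Lemma~\ref{lem-star}(ii), the half-space $\{s:\langle s,x\rangle\ge G\}$ has probability at least $p=\frac1{2N}e^{-(1+10\alpha)t^2/2}$. We have
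\[
mp\ge\tfrac12N^{2k\alpha-1},\qquad 2k\alpha\ge320,\qquad (d+1)\ln(1/p)=O(kN^2\ln N).
\]
By Fact~\ref{fact-net}, with probability at least $0.99$ each of these half-spaces contains a row of $A$.\qed
\end{proof}

\begin{theorem}\label{thm-hard}
Let $\epsilon\in(0,1)$ be a constant. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no randomized polynomial time algorithm approximates $Rad_{d-1}(P)$ within the factor $(1-\epsilon)\sqrt{2\ln n}$ for all sufficiently large $n$. This holds even if $P$ has integer coordinates, $P=-P$, and $d\le n^\epsilon$.
\end{theorem}
\begin{proof}
Take $\alpha=\epsilon/20$. Let $P$ consist of the rows of $A$ and their negatives, so that $n=2m$. By (\ref{eq-width}) and Lemma~\ref{lem-gap}, we have $Rad_{d-1}(P)\le|U|^{-1/2}$ if the value is $1$. If the value is at most $(\ln N)^{-3}$, then $Rad_{d-1}(P)\ge G|U|^{-1/2}$ with probability at least $0.99$.

For large $N$ we have $2\ln n\le(1+12\alpha)t^2$, and therefore
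\begin{equation}\label{eq-G}
G\ge\frac{1-\alpha}{1+6\alpha}\sqrt{2\ln n}\ge(1-7\alpha)\sqrt{2\ln n}.
\end{equation}
An algorithm with the stated ratio would thus distinguish the two cases, which is NP-hard. Lastly, $d\le N^2\le e^{\alpha t^2/2}\le n^\epsilon$.\qed
\end{proof}

\begin{remark}
The hardness is not confined to hyperplanes. Appending zero coordinates to the points does not change $Rad_j(P)$, because projecting a flat to the original space increases neither its dimension nor its distances to $P$. Also, by (\ref{eq-width}), Theorem~\ref{thm-hard} applies to the problem of maximizing $\|x\|$ over a polytope $\{x:\|Ax\|_\infty\le1\}$.
\end{remark}

\begin{corollary}\label{cor-out}
Let $\epsilon\in(0,1)$ be a constant and assume $\mathrm{NP}\not\subseteq\mathrm{BPP}$. No randomized polynomial time algorithm can, given $P$, $j$ and an arbitrary sufficiently small $\eta>0$, find a $j$-flat that has all but $\eta n$ points within distance $(1-\epsilon)\sqrt{2\ln(1/\eta)}\cdot Rad_j(P)$.
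\end{corollary}
\begin{proof}
Apply such an algorithm to the instances of Theorem~\ref{thm-hard} with $\eta=1/(2n)$. It may not discard any point, and $\ln(1/\eta)=(1+o(1))\ln n$.\qed
\end{proof}

Repeating every point equally often shows that the corollary also holds when $\eta n$ is large. Taking $\eta=(1+\delta)\gamma$, we see that the bi-criteria problem of~\cite{Ding} has no algorithm with time polynomial in $j$, $d$ and $1/\gamma$, even if the ratio $1+\epsilon$ is relaxed to $(1-\epsilon)\sqrt{2\ln(1/\gamma)}$. Our lower bound uses values of $\eta$ that are polynomially small in $j$. We do not know the threshold for a constant $\eta$.

\section{Matching Algorithms}

We first give a polynomial time algorithm, and then make its running time independent of $n$. As is customary, we regard semidefinite programs and eigenvector computations as solved exactly. A small relative error would affect only the lower order terms.

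\subsection{A Polynomial Time Algorithm}

We use the semidefinite relaxation of~\cite{VVYZ}, in an affine form. For $p\in\R^d$, let $\hat p=(p,1)$. The program minimizes $\rho$ subject to
\begin{equation}\label{eq-sdp}
Z=\begin{pmatrix}X&y\\y^T&z\end{pmatrix}\succeq0,\qquad X\preceq I,\qquad\tr X=d-j,\qquad\hat p^TZ\hat p\le\rho\quad(p\in P).
\end{equation}
For any $j$-flat $F$, the function $\dist(p,F)^2$ has the form $\hat p^TZ\hat p$, where $X$ is an orthogonal projection of rank $d-j$. So the optimum is at most $Rad_j(P)^2$. Given an optimal solution, let $c=-X^+y$, where $X^+$ is the pseudo-inverse. Since $Z\succeq0$, completing the square gives
\begin{equation}\label{eq-Xc}
(p-c)^TX(p-c)\le\hat p^TZ\hat p\le Rad_j(P)^2\qquad(p\in P).
\end{equation}
To obtain the optimal constant, we round the large and the small eigenvalues of $X$ separately.

\begin{lemma}\label{lem-round}
Let $0\preceq X\preceq I$ with $\tr X=d-j$, let $c\in\R^d$, and let $\beta\in(0,1/2]$. In polynomial time we can sample a $j$-flat $F$ such that, for every $p\in\R^d$,
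\[
\Pr\big[\dist(p,F)^2>\phi(\beta)^2\,(p-c)^TX(p-c)\big]\le\beta,
\]
where $\phi(\beta)=\sqrt{2\ln(1/\beta)}+O(1)$.
\end{lemma}
\begin{proof}
Let $L=2+\sqrt{\ln(1/\beta)}$. Let $\lambda_i$ be the eigenvalues of $X$, with orthonormal eigenvectors $f_i$. Call $\lambda_i$ \emph{large} if $\lambda_i\ge1/L$, and let $h$ be the number of large eigenvalues. They sum to at most $h$, so the small ones sum to at least $g=d-j-h$.

If $g>0$, we form $g$ disjoint groups of small eigenvalues, closing each group as soon as its sum exceeds $1-1/L$. Each group has sum at most $1$, so enough eigenvalues remain for the next one. For a group $J$ with sum $\lambda_J$, define
\[
z_J=\lambda_J^{-1/2}\sum_{i\in J}\sigma_i\sqrt{\lambda_i}\,f_i
\]
using random signs $\sigma_i$. The vectors $z_J$ and the large eigenvectors are orthonormal. Their span $W$ has dimension at least $d-j$. Let $F$ be any $j$-flat containing $c+W^\perp$.

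Put $q=p-c$. Then $\dist(p,F)$ is at most the length of the projection of $q$ onto $W$. If $q^TXq=0$, this projection is zero, so assume by scaling that $q^TXq=1$. The large eigenvectors contribute at most $L$ to the squared length. The numbers $\langle z_J,q\rangle$ are independent sums of the form in (\ref{eq-rad}), and their variances $w_J$ sum to at most $(1-1/L)^{-1}$. For $\theta=(1-1/L)^2/2$, we obtain
\[
\E\exp\Big(\theta\sum_J\langle z_J,q\rangle^2\Big)\le\prod_J(1-2\theta w_J)^{-1/2}\le\Big(1-2\theta\sum_Jw_J\Big)^{-1/2}\le\sqrt L .
\]
By Markov's inequality, the lemma holds with
\[
\phi(\beta)^2=L+\theta^{-1}\ln(\sqrt L/\beta)=2\ln(1/\beta)+O\big(\sqrt{\ln(1/\beta)}\big).
\]
Taking square roots completes the proof.\qed
\end{proof}

\begin{theorem}\label{thm-poly}
There is a randomized polynomial time algorithm that, given $P$ and $j$, returns with probability at least $3/4$ a $j$-flat within distance $(\sqrt{2\ln n}+O(1))\,Rad_j(P)$ of every point of $P$.
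\end{theorem}
\begin{proof}
Solve (\ref{eq-sdp}) and apply Lemma~\ref{lem-round} with $\beta=1/(4n)$. The claim follows from (\ref{eq-Xc}) and a union bound.\qed
\end{proof}

\subsection{A Sub-linear Time Algorithm}

Solving (\ref{eq-sdp}) on a sample directly would require, through Fact~\ref{fact-net}, a sample size that depends on $d$. We first reduce the dimension by passing to the affine hull of a few input points, in the spirit of~\cite{HV,SV}. The following lemma shows that this loses little.

\begin{lemma}\label{lem-hull}
Suppose that $p_1,\dots,p_s$ lie within distance $r$ of a $j$-flat $F$. Then at most $2(j+1)$ of these points have distance more than $2r$ from the affine hull of the others.
\end{lemma}
\begin{proof}
Let $p_1,\dots,p_h$ be such points. For each $i\le h$, there is an affine function $f_i$ that equals $1$ at $p_i$ and $0$ at the other points, and whose gradient $g_i$ satisfies $2r\|g_i\|\le1$. Write $p_l=q_l+y_l$ with $q_l\in F$ and $\|y_l\|\le r$. Then
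\[
I_h=M+C,\qquad\text{where }M=(f_i(q_l))_{i,l\le h}\text{ and }C=(\langle g_i,y_l\rangle)_{i,l\le h}.
\]
The matrix $M$ has rank at most $j+1$. Let $\Pi$ be the orthogonal projection onto its kernel, so that $\Pi=C\Pi$. By the Cauchy--Schwarz inequality for the Frobenius norm,
\[
h-j-1\le\tr\,\Pi=\tr(C\Pi)\le\Big(\sum_i\|g_i\|^2\Big)^{1/2}\Big(\sum_l\|y_l\|^2\Big)^{1/2}\le h/2 .
\]
Hence $h\le2(j+1)$.\qed
\end{proof}

\begin{algorithm}
\caption{Sub-linear Time Flat Fitting}\label{alg-sub}
\begin{algorithmic}[1]
\REQUIRE A point set $P\subset\R^d$, an integer $1\le j<d$, and $\eta\in(0,1/2]$.
\STATE Let $s_1=\lceil200(j+1)/\eta\rceil$ and $s_2=\lceil C_0s_1^2\eta^{-1}\ln(1/\eta)\rceil$, for a large absolute constant $C_0$.
\STATE Sample $s_1$ points of $P$ independently and uniformly, and let $K$ be their affine hull. If $\dim K\le j$, output a $j$-flat containing $K$ and stop.
\STATE Sample $s_2$ further points and project them onto $K$. Solve (\ref{eq-sdp}) inside $K$ for the projected points, obtaining $X$ and $c$.
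\STATE Apply Lemma~\ref{lem-round} inside $K$ with $\beta=\eta/100$, and output the resulting flat $F$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm-sub}
Algorithm~\ref{alg-sub} reads $O(j^2\eta^{-3}\log(1/\eta))$ points and runs in time $\mathrm{poly}(j/\eta)\cdot d$. Let $0\le\gamma\le\frac1{10(s_1+s_2)}$. With probability at least $3/4$, all but $\eta n$ points of $P$ lie within distance
\[
\big(\sqrt{2\ln(1/\eta)}+O(1)\big)\,Rad_j(P,\gamma)
\]
of the output flat.
\end{theorem}
\begin{proof}
Let $r=Rad_j(P,\gamma)$, attained by the subset $P_{opt}$, and let $\nu$ be the uniform distribution on $P_{opt}$. With probability at least $0.9$, all the sampled points belong to $P_{opt}$. Condition on this event. The sampled points are then independent with distribution $\nu$. Write $p_K$ for the projection of $p$ onto $K$. We bound three exceptional sets.

\emph{Points far from $K$.} Add one fresh point to the first sample. By Lemma~\ref{lem-hull} and symmetry, its distance from $K$ exceeds $2r$ with probability at most $2(j+1)/(s_1+1)\le\eta/100$. By Markov's inequality, the set $\{p:\dist(p,K)>2r\}$ has $\nu$-measure at most $\eta/4$ with probability at least $0.96$. If the algorithm stops in Step 2, this is the only exceptional set.

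\emph{Points violating the relaxation.} Projecting the optimal flat onto $K$ shows that the projected sample lies within distance $r$ of a $j$-flat in $K$. By (\ref{eq-Xc}), the set
\[
\{p:(p_K-c)^TX(p_K-c)>r^2\}
\]
contains no point of the second sample. This set is defined by a quadratic inequality in fewer than $s_1$ variables. By Fact~\ref{fact-net}, it has $\nu$-measure at most $\eta/4$ with probability at least $0.99$.

\emph{Points lost in the rounding.} By Lemma~\ref{lem-round} and Markov's inequality, the set
\[
\{p:\dist(p_K,F)^2>\phi(\beta)^2(p_K-c)^TX(p_K-c)\}
\]
has $\nu$-measure at most $\eta/4$ with probability at least $0.96$.

All of these events hold together with probability at least $3/4$. Every point of $P_{opt}$ outside the three sets satisfies
\[
\dist(p,F)^2=\dist(p,K)^2+\dist(p_K,F)^2\le\big(4+\phi(\eta/100)^2\big)r^2 .
\]
The remaining points form at most a $3\eta/4+\gamma\le\eta$ fraction of $P$. Apart from computing a basis of $K$, projecting the samples and writing the output, all the work takes place in dimension less than $s_1$. This gives the running time.\qed
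\end{proof}

\section{The Extension: Quadratic Programming}\label{sec-qp}

Lemma~\ref{lem-gap} gives a polytope over which a convex quadratic function is hard to maximize. By moving its constraints into the objective, we can replace this polytope with a cube.

\begin{theorem}\label{thm-qp}
Let $\epsilon\in(0,1)$ be a constant. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no randomized polynomial time algorithm achieves either of the following for all sufficiently large $n$:
\begin{enumerate}
\item[(i)] approximating $\max\{y^TMy:y\in[-1,1]^n\}$ within $(2-\epsilon)\ln n$, for symmetric matrices $M$;
\item[(ii)] approximating $\max\{y^TMy:y\in\{-1,1\}^n\}$ within $(1-\epsilon)\ln n$, for symmetric matrices $M$ with zero diagonal.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $\alpha=\epsilon/40$, and let $A$, $m$, $d$ and $G$ be as in Section~\ref{sec-hard}. On $[-1,1]^d\times[-1,1]^m$, consider the quadratic form
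\[
q(x,f)=\|x\|^2/|U|-\|Ax-f\|^2 .
\]
If the label cover instance has value $1$, then $q(x^*,Ax^*)=1$. If (\ref{eq-gap}) holds, put $\rho=\|x\|/\sqrt{|U|}$. Then $\|Ax-f\|\ge\max\{G\rho-1,0\}$, and so
\[
q(x,f)\le\max_{\rho\ge0}\big(\rho^2-\max\{G\rho-1,0\}^2\big)=\frac1{G^2-1}.
\]
There are $n_1=d+m\le2m$ variables. By (\ref{eq-G}), the gap $G^2-1$ is at least $(2-29\alpha)\ln n_1$ for large $N$. This proves (i).

For (ii), we remove the diagonal by an averaging device that also appears in~\cite{ABHKS}. Let $M$ be the matrix of $q$. Then
\[
|\tr M|\le d+\|A\|_F^2+m\le3mN^4 .
\]
Replace each variable by the average of $T=6mN^5$ new variables in $\{-1,1\}$, and delete the diagonal of the resulting form. On the Boolean cube, this deletion changes the objective by the constant $-\tr(M)/T$, whose absolute value is at most $1/N$.

Since $T$ is even, each of $-1$, $0$ and $1$ is such an average. Hence the optimum is at least $1-1/N$ in the first case, and at most $1/(G^2-1)+1/N$ in the second. The gap is $(1-o(1))(1-\alpha)^2t^2$. The number of variables is $n_2=n_1T\le12m^2N^5$, so $\ln n_2\le(1+12\alpha)t^2$. For large $N$, the gap is therefore at least $(1-15\alpha)\ln n_2$.\qed
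\end{proof}

The rounding of~\cite{NRT} has ratio $(2+o(1))\ln n$ over the cube, so part (i) is tight, including its constant. Part (ii) matches the $O(\log n)$-approximation of~\cite{NRT,CW} up to a constant factor.

\end{document}
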